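\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\coAlg}{coAlg}
\DeclareMathOperator{\Bialg}{Bialg}
\DeclareMathOperator{\Co}{Co}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fact}{Fact}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Ar}{Ar}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
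\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\BB}{\mathbf B}
\newcommand{\MM}{\mathbf M}
\newcommand{\As}{\mathsf{As}}
\newcommand{\Bi}{\mathsf{Bi}}
\newcommand{\SM}{\mathrm{SM}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\nun}{\mathrm{nu}}
\newcommand{\z}{\mathfrak z}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title[The Gerstenhaber--Schack conjecture for arbitrary bialgebras]{Deformation theory of arbitrary bialgebras and the Gerstenhaber--Schack conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cup product on the Gerstenhaber--Schack complex of a differential graded bialgebra extends to an $E_3$-algebra structure. We assume no conilpotence, connectivity, finiteness or antipode, and we work over any commutative ring, provided the underlying complex is cofibrant. Over any field, this $E_3$-algebra determines the formal moduli problem of the bialgebra. In characteristic zero, its underlying $L_\infty$-algebra is the deformation $L_\infty$-algebra of Merkulov and Vallette. This extends to all bialgebras the solution of the Gerstenhaber--Schack conjecture given by Ginot and Yalin for connected conilpotent bialgebras in characteristic zero. Along the way, we show that the classical prop of bialgebras also classifies bialgebras in symmetric monoidal $\infty$-categories.
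\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Hochschild complex of an associative algebra has a cup product and, after a shift, a Lie bracket which governs deformations. By the solution of Deligne's conjecture, both come from one action of the little $2$-disks operad. For a bialgebra, the Hochschild complex is replaced by the double complex of Gerstenhaber and Schack \cite{GS}. It has a cup product, and Merkulov and Vallette \cite{MV} equipped its shift with an $L_\infty$-structure governing deformations, using Markl's resolution of the prop of bialgebras \cite{Mar}. Questions of Gerstenhaber--Schack and of Kontsevich \cite{Ko} led to the expectation that these two structures come from one action of the little $3$-disks operad. Following \cite{GY}, we call this the Gerstenhaber--Schack conjecture. Both requirements matter: in characteristic zero, any Lie algebra comes from a non-unital $E_3$-algebra with zero product.

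The closest result is that of Ginot and Yalin \cite[Theorem 0.6, Corollary 0.7]{GY}. They treat connected conilpotent bialgebras in non-negatively graded chain complexes over a field of characteristic zero, by Koszul duality with $E_2$-algebras. These hypotheses exclude, for instance, the algebra of any non-trivial group and the Drinfeld--Jimbo quantum groups. Shoikhet \cite{Sho} constructed a homotopy $3$-algebra structure for Hopf algebras, using the antipode. Hinich and Lemberg \cite{HL} point out that its relation with deformation theory and with the bracket of \cite{MV} is unknown. For finite dimensional Hopf algebras there is also a construction on cohomology \cite{FK}. On the categorical side, Batanin and Davydov \cite{BD} obtained an $E_3$-structure on the Davydov--Yetter complex, and larger complexes are studied in \cite{PS,PT}. Following Lurie and Francis \cite{DAGX,Fra}, D.~Chen \cite{Ch1} and Y.~Chen \cite{Ch2} showed that higher centers control the deformations of higher categories and of monoidal categories.

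In this paper we prove the conjecture for all bialgebras.

\subsection{From bialgebras to $E_3$-algebras}
Let $B$ be a unital and counital $\mathbb Z$-graded dg bialgebra. For $a,b\in\{0,1\}$ put
\[
C_{a,b}(B)=\prod_{m\ge a,\ n\ge b}\Hom(B^{\otimes m},B^{\otimes n})[-m-n].
\]
The deformation complex is $C_{GS}(B)=C_{1,1}(B)$, and the full complex is $C^{full}_{GS}(B)=C_{0,0}(B)$.

\begin{thm}\label{T:E3}
Let $k$ be a commutative ring and let $B$ be a dg bialgebra over $k$ whose underlying complex is cofibrant, which is no condition when $k$ is a field.

(1) The dg algebra $(C^{full}_{GS}(B),\cup)$ is equivalent to the underlying algebra of a unital $E_3$-algebra.

(2) The three other dg algebras $(C_{a,b}(B),\cup)$ lift to non-unital $E_3$-algebras, and the square of inclusions between the four complexes lifts to a commutative square of non-unital $E_3$-algebras.
\end{thm}

We write $\z(B)$ for the $E_3$-algebra lifting $C_{GS}(B)$. It is defined more generally for every \emph{homotopy bialgebra}, that is, every coalgebra in algebras in the derived $\infty$-category $D(k)$. We obtain it from threefold endomorphisms of the $2$-category of module categories over $\mathrm{LMod}_B$, together with a base point and an augmentation. The relevance of this $2$-category was suggested in \cite{HL}, and the use of iterated endomorphisms is as in \cite{DAGX,Fra,Ch1}.

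\subsection{Moduli problems and the Gerstenhaber--Schack conjecture}
For an artinian algebra $R$ with maximal ideal $\m_R$, let $\Def_B(R)$ be the space of bialgebras in $D(R)$ equipped with an equivalence between their reduction and $B$. When $B$ and $R$ are concentrated in degree zero, this is the usual groupoid of flat deformations.

\begin{thm}\label{T:Def}
Let $B$ be a homotopy bialgebra over a field $k$.

(1) There is an equivalence of $E_3$-groups, natural in $R$,
\[
\Omega^3\Def_B(R)\simeq 1+\z(B)\otimes\m_R .
\]
The formal moduli problem associated to $\Def_B$ is the one associated to the threefold delooping of the right hand side. If $H^i(B)=0$ for $i\gg0$, then $\Def_B$ is itself a formal moduli problem.

(2) If $k$ has characteristic zero, the $L_\infty$-algebra $\z(B)[2]$ underlying $\z(B)$ is quasi-isomorphic to the deformation $L_\infty$-algebra $\g^+$ of $B$ over the prop of bialgebras.
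\end{thm}

The $L_\infty$-algebra $\g^+$ is that of \cite{MV,Mer}. It is denoted $g^{\varphi^+}_{Bialg^+,B}$ in \cite{GY}, and we recall it in Section~\ref{S:Ident}. The two theorems together give:

\begin{cor}[Gerstenhaber--Schack conjecture]
For every dg bialgebra $B$ over a field of characteristic zero, the cup product of $C_{GS}(B)$ and the deformation $L_\infty$-structure of $C_{GS}(B)[2]$ are induced by a single non-unital $E_3$-algebra structure.
\end{cor}

Theorem~\ref{T:Def}(2) requires a comparison between two notions of homotopy bialgebra. Let $\Bi$ be the prop, in sets, of bialgebras without unit or counit.

\begin{thm}\label{T:Prop}
For every symmetric monoidal $\infty$-category $\V$, evaluation on the generating bialgebra is an equivalence
\[
\Fun^\otimes(\Bi,\V)\simeq\coAlg^{\nun}(\Alg^{\nun}(\V)).
\]
\end{thm}

For ordinary categories, the description of the prop of bialgebras by spans is due to Pirashvili \cite{Pir} and Lack \cite{Lack}. Theorem~\ref{T:Prop} gives an instance of a question of Berman \cite[\S5.1]{Ber} on tensor products of symmetric monoidal $\infty$-categories.

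\subsection{The symmetric bialgebra}
Our last result shows that the number $3$ is optimal, and that the formality predicted by Kontsevich holds for our structure. Formality for the structure of \cite{GY} is stated there as Theorem 0.8.

\begin{cor}\label{C:Sym}
Let $V$ be a vector space of finite dimension at least $2$ over a field of characteristic zero. The $E_3$-algebra $C^{full}_{GS}(\Sym V)$ is formal, and its cohomology is $\Lambda(V\oplus V^*)$ with a non-zero multiple of the bracket given by the duality pairing. Neither this $E_3$-algebra nor $\z(\Sym V)$ lifts to an $E_4$-algebra.
\end{cor}

\subsection{Perspectives}
Our $E_3$-structure is given by a universal property, and we do not produce formulas for an action of a chain operad. We identify its underlying associative and Lie structures. We do not prove that it agrees, as an $E_3$-structure, with those of \cite{GY} or \cite{Sho} when these are defined. Such a comparison would be a natural next step.

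\section*{Notations}
\begin{itemize}
\item Complexes are graded cohomologically. Cofibrant refers to the projective model structure. Operads, limits and colimits are understood in the $\infty$-categorical sense unless we are working with explicit complexes.
\item $\X^\simeq$ is the maximal $\infty$-groupoid of $\X$. We write $\SM$ for the $\infty$-category of symmetric monoidal $\infty$-categories, and $\Sigma$ for the groupoid of finite sets.
\item $\Alg$ and $\coAlg$ denote associative algebras and coassociative coalgebras. The superscript $\nun$ means without unit or counit. We write $\Bialg=\coAlg\circ\Alg$ and $\Bialg^{\nun}=\coAlg^{\nun}\circ\Alg^{\nun}$.
\item $\Co(\X)$ is the $\infty$-category of triples $(C,M,C')$ formed by two coalgebras in $\X$ and a $C$-$C'$-bicomodule.
\item $GL_1(A)$ is the space of invertible elements of an algebra $A$, and $\mathbb B^3$ is the threefold delooping of an $E_3$-group.
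\item $\mathcal A_\bullet$ is the simplicial commutative dg algebra of polynomial forms on simplices.
\item We pass to a larger universe whenever we take presheaves on a large category.
\end{itemize}

\section{Recollections}

\subsection{Bialgebras and Gerstenhaber--Schack complexes}\label{S:GS}
Algebras over an operad $O$ in $\V\in\SM$ are symmetric monoidal functors out of the envelope of $O$. Coalgebras are symmetric monoidal functors out of its opposite. With the pointwise tensor product, the constructions $\Alg$, $\coAlg$, $\Co$ and $\Fun(I,-)$ therefore commute with each other. They preserve limits and fully faithful functors. The unit $1$ of $\V$ is a zero object of $\Bialg(\V)$. The functor from cofibrant complexes to $D(k)$ is symmetric monoidal, so a dg bialgebra as in Theorem~\ref{T:E3} defines a homotopy bialgebra.

Let $B$ be a dg bialgebra, and let $\Delta^{(n)}:B\to B^{\otimes n}$ be the iterated coproduct, with $\Delta^{(0)}=\epsilon$. Let
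\[
C^n(B)=\prod_{m\ge0}\Hom(B^{\otimes m},B^{\otimes n})[-m]
\]
be the Hochschild cochain algebra of $B$ with coefficients in the algebra $B^{\otimes n}$. The cobar resolution $B\to B\otimes B^{\otimes\bullet}\otimes B$ is a cosimplicial algebra in bicomodules, and its terms are cofree. Composition with $\pi=\epsilon\otimes\mathrm{id}\otimes\epsilon$ thus identifies $\Hom(B^{\otimes m},B^{\otimes n})$ with the complex of bicomodule maps $B^{\otimes m}\to B^{\otimes(n+2)}$. This makes $C^\bullet(B)$ a cosimplicial dg algebra.

Its total complex is $C^{full}_{GS}(B)$, and the Alexander--Whitney product on it is the cup product. Explicitly, for $f$ and $g$ of bidegrees $(m,n)$ and $(m',n')$, and for $x\in B^{\otimes m}$ and $y\in B^{\otimes m'}$,
\begin{equation}\label{eq:cup}
(f\cup g)(x\otimes y)=\pm f(x')\,\Delta^{(n)}(\mu y')\otimes\Delta^{(n')}(\mu x'')\,g(y''),
\end{equation}
where $\mu$ is the iterated product and we use Sweedler notation. A cochain is \emph{normalized} if it vanishes when one argument is $1$ and is killed by $\epsilon$ in each output. In each $C_{a,b}(B)$ the normalized cochains form a quasi-isomorphic subalgebra. All this applies to a diagram of dg bialgebras, with natural transformations in place of $\Hom$.

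\subsection{Module categories and centralizers}
Let $\X$ be presentably symmetric monoidal. Let $\Pr(\X)$ be the $\infty$-category of $\X$-modules in presentable $\infty$-categories. It is closed symmetric monoidal and has small limits. We use the following results of \cite[\S\S4.8.4--4.8.5]{HA}.

The functor $\Theta:A\mapsto\mathrm{RMod}_A(\X)$, with $A$ as base point, is a fully faithful symmetric monoidal functor
\[
\Theta:\Alg(\X)\longrightarrow\Pr(\X)_{1/},
\]
compatible with extension of scalars in $\X$. Its right adjoint sends a pointed category to the endomorphism algebra of the base point. This right adjoint is lax symmetric monoidal, so it sends $E_n$-algebras to $E_{n+1}$-algebras. Morphisms $\Theta A\to\Theta A'$ in $\Pr(\X)$ are $A$-$A'$-bimodules, and $\Theta A$ is dualizable with dual $\mathrm{LMod}_A(\X)$.

\begin{lem}\label{L:cent}
Let $X\to X'$ be a map of algebras in $\X\in\SM$.

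(1) For $A\in\Alg(\X)$, the space $\Map_{\Alg(\X)_{X/}}(A\otimes X,X')$ is the space of $(A\otimes X)$-$X'$-bimodules $N$ equipped with an equivalence of $X$-$X'$-bimodules $N\simeq X'$. This is natural in $\X$, and composition with an algebra map $X'\to X''$ corresponds to extension of scalars.

(2) Let $\mathcal Y\to\X$ be a colimit-preserving symmetric monoidal functor of presentably symmetric monoidal $\infty$-categories. As a functor of $A\in\Alg(\mathcal Y)$, the space in (1) is represented by the endomorphism algebra in $\mathcal Y$ of the $X$-$X'$-bimodule $X'$. The underlying object of this algebra represents
\[
U\longmapsto\Map_{X\text{-}X}(U\otimes X,X')\simeq\Tot\Map_\X(U\otimes X^{\otimes\bullet},X').
\]
\end{lem}

\begin{proof}
By the Yoneda embedding we may assume that $\X$ is presentably symmetric monoidal. Since $\Theta$ is fully faithful, an algebra map $A'\to X'$ is an $A'$-$X'$-bimodule with an identification of its underlying right module with $X'$. Apply this to $A'=A\otimes X$ and to $A'=X$, and take the fiber. This gives (1).

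An $(A\otimes X)$-$X'$-bimodule is a left $A$-module in $X$-$X'$-bimodules. Hence the first assertion of (2) is the universal property of endomorphism algebras \cite[\S4.7.1]{HA}. The second follows from $X'=X\otimes_XX'$ and the bar resolution of $X$.
\end{proof}

\subsection{Formal moduli problems}\label{S:FMP}
Let $k$ be a field. Artinian algebras are the small augmented $E_\infty$-algebras of \cite{DAGX}. In characteristic zero we represent them by finite dimensional local commutative dg algebras in non-positive degrees, and formal moduli problems are equivalent to $L_\infty$-algebras through $\g\mapsto\MC_\bullet(\g\otimes\m_R)$ \cite{DAGX,Pri}.

Let $F$ be a functor from artinian algebras to spaces with $F(k)\simeq *$, and let $F\to F^\wedge$ be its universal map to a formal moduli problem. We use \cite[Theorem 5.1.9]{DAGX}, which applies over any field by \cite{BM}. It says that the following are equivalent:
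\begin{itemize}
\item $F\to F^\wedge$ is $(n-2)$-truncated;
\item $F$ has an $(n-2)$-truncated map to some formal moduli problem;
\item $F(R_0\times_{R_{01}}R_1)\to F(R_0)\times_{F(R_{01})}F(R_1)$ is $(n-2)$-truncated whenever the maps $R_i\to R_{01}$ are surjective on $H^0$.
\end{itemize}
In that case $\Omega^nF\simeq\Omega^nF^\wedge$.

For an augmented $E_3$-algebra $A=k\oplus\mathfrak a$, we define the $E_3$-group $1+\mathfrak a\otimes\m_R$ as the total fiber of the square formed by $GL_1(A\otimes R)$, $GL_1(A)$, $GL_1(R)$ and $GL_1(k)$. For $R$ artinian its underlying space is $\Omega^\infty(\mathfrak a\otimes\m_R)$.

In characteristic zero, the functor $\mathfrak a\mapsto\mathfrak a[2]$ from non-unital $E_3$-algebras to Lie algebras has a left adjoint $U_3$. Moreover $k\oplus U_3\mathfrak h\simeq C^{CE}_*(\Omega^3\mathfrak h)$ as augmented $E_3$-algebras \cite[Theorems A and B]{Knu}.

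\begin{lem}\label{L:loops}
(1) Every formal moduli problem $F$ satisfies $F\simeq(\mathbb B^3\Omega^3F)^\wedge$. Hence $\Omega^3$ is fully faithful as a functor from formal moduli problems to functors with values in $E_3$-groups.

(2) In characteristic zero, suppose that $\Omega^3\MC_\bullet(\g\otimes\m_R)\simeq1+\mathfrak a\otimes\m_R$ as $E_3$-groups, naturally in $R$. Then $\g\simeq\mathfrak a[2]$ as $L_\infty$-algebras.
\end{lem}

\begin{proof}
(1) The map $\mathbb B^3\Omega^3F\to F$ is $1$-truncated. So $(\mathbb B^3\Omega^3F)^\wedge\to F$ is an equivalence on $\Omega^3$, hence on tangent spectra, hence an equivalence. For a second formal moduli problem $F'$ we get
\[
\Map(F,F')\simeq\Map(\mathbb B^3\Omega^3F,F')\simeq\Map_{E_3}(\Omega^3F,\Omega^3F').
\]

(2) The functor $C_*^{CE}$ goes from Lie algebras to complexes under and over $k$. It preserves colimits and takes products to tensor products. On the Lie algebra of $\operatorname{Spec}R$ its value is the dual coalgebra $R^\vee$ \cite[\S2]{DAGX}. Its lax monoidal right adjoint therefore sends $k\oplus\mathfrak a$ to the formal moduli problem $1+\mathfrak a\otimes\m_R$, with the products induced by the multiplication of $R$. Passing to $E_3$-algebras in this adjunction and using (1), we find, naturally in the Lie algebra $\mathfrak h$,
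\[
\Map(\mathfrak h,\g)\simeq\Map_{E_3}(\Omega^3\mathfrak h,\Omega^3\g)
\simeq\Map^{aug}_{E_3}(C_*^{CE}(\Omega^3\mathfrak h),k\oplus\mathfrak a)\simeq\Map(\mathfrak h,\mathfrak a[2]).\qedhere
\]
\end{proof}

\section{Bialgebras versus $E_3$-algebras}

The purpose of this section is to prove Theorem~\ref{T:E3}. We construct the $E_3$-algebras, describe the functors which their underlying algebras represent, and then compare with the explicit complexes.

\subsection{The construction}
Let $\V$ be presentably symmetric monoidal and let $B\in\Bialg(\V)$. Consider the diagram of bialgebras $1\to B\to1$, indexed by $[2]=\{0<1<2\}$. For a non-empty subset $I\subset[2]$, let $\BB=\BB_I$ be its restriction to $I$.

Put $\PP=\Pr(\V)$. Then $\Theta\BB$ is a diagram of dualizable coalgebras in $\PP$. Its dual is a diagram $\C:I^{\op}\to\Alg(\PP)$, whose value at $1$ is the monoidal category $\mathrm{LMod}_B$. Embed $\PP$ in its category of presheaves $\widehat\PP$, with the Day convolution product, and put $\QQ=\Pr(\widehat\PP)$. Applying $\Theta$ again gives
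\[
\MM_I=\Theta\C\in\Fun(I^{\op},\QQ).
\]
Since $\QQ$ is closed and has finite limits, $\MM_I$ has an endomorphism algebra $\mathcal E_I\in\Alg(\QQ)$. Let $\D_I\in\Alg_{E_2}(\widehat\PP)$ be the endomorphism algebra of the unit of $\mathcal E_I$.

\begin{lem}\label{L:D}
The object $\D_I$ represents $\mathcal U\mapsto\Map_{\C\text{-}\C}(\mathcal U\otimes\C,\C)$, where bimodules are taken in $\Fun(I^{\op},\widehat\PP)$, and its unit corresponds to $\mathrm{id}_\C$. It belongs to $\PP$.
\end{lem}

\begin{proof}
For $\mathcal T\in\Alg(\widehat\PP)$ we have natural equivalences
\[
\Map(\mathcal T,\D_I)\simeq\Map_{1/}(\Theta\mathcal T,\mathcal E_I)
\simeq\Map_{\MM_I/}(\Theta\mathcal T\otimes\MM_I,\MM_I)
\simeq\Map_{\C/}(\mathcal T\otimes\C,\C).
\]
The last space is taken in diagrams of algebras, and the last equivalence holds because $\Theta$ is fully faithful and symmetric monoidal. Lemma~\ref{L:cent}(2) gives the first assertion. It also writes $\D_I$ as a small limit of the internal homs from $\C_i^{\otimes n}$ to $\C_j$. The Yoneda embedding preserves small limits and internal homs, so $\D_I\in\PP$.
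\end{proof}

\begin{defn}
We let $\Z_I(B)\in\Alg_{E_3}(\V)$ be the endomorphism algebra of the unit of $\D_I$.
\end{defn}

By construction, an $E_3$-algebra map $A\to\Z_I(B)$ is the same as an action of the algebra $\Theta\Theta A\in\Alg(\QQ)$ on $\MM_I$. Restricting diagrams gives maps $\Z_I\to\Z_{I'}$ for $I'\subset I$, functorially in the inclusions. If $1\notin I$, then $\MM_I$ is constant on the unit and $\Z_I=1$. So $\Z_I$ is augmented whenever $I\neq\{1\}$. We define $\z(B)$ to be the augmentation ideal of $\Z_{[2]}(B)$. For $I=\{1\}$, the category $\D_I$ is the derived Drinfeld center of $\mathrm{LMod}_B$.

\subsection{The underlying associative algebra}
Put $\W=\Alg(\Fun(I,\V))$, so that $\BB$ is a coalgebra in $\W$. In $\Co(\W)$ consider the regular bicomodule and its cobar resolution,
\[
X=(\BB,\BB,\BB)\longrightarrow Q^\bullet,\qquad Q^n=(\BB,\BB^{\otimes(n+2)},\BB).
\]
For $A\in\Alg(\V)$ write $A\otimes X=(\BB,A\otimes\BB,\BB)$. It is an object under $X$.

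\begin{prop}\label{P:alg}
(1) There is a natural equivalence
\[
\Map_{\Alg(\V)}(A,\Z_I)\simeq\Map_{\Co(\W)_{X/}}(A\otimes X,X).
\]

(2) The functor $A\mapsto\Map_{\Co(\W)_{X/}}(A\otimes X,Q^n)$ is represented by the endomorphism algebra $H^n$ of the $\BB$-$\BB^{\otimes n}$-bimodule $\BB^{\otimes n}$. Its underlying object is $\Tot\underline{\Hom}(\BB^{\otimes\bullet},\BB^{\otimes n})$, where $\underline{\Hom}$ is the $\V$-valued hom of $\Fun(I,\V)$. We have $\Z_I\simeq\Tot H^\bullet$ as associative algebras.
\end{prop}

\begin{proof}
(1) By adjunction and Lemma~\ref{L:D}, the left hand side is the space of $\C$-bimodule maps $\Theta A\otimes\C\to\C$ with an identification of their restriction along $1\to\Theta A$ with $\mathrm{id}_\C$.

Duality exchanges objectwise dualizable $\C$-bimodules and objectwise dualizable $\Theta\BB$-bicomodules. Thus, naturally in a dualizable $\mathcal U\in\PP$,
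\[
\Map_{\C\text{-}\C}(\mathcal U\otimes\C,\C)\simeq
\Map_{\mathrm{bicomod}}(\Theta\BB,\mathcal U^\vee\otimes\Theta\BB)\simeq
\Map_{\mathrm{bicomod}}(\mathcal U\otimes\Theta\BB,\Theta\BB).
\]
Apply this to $1\to\Theta A$ and take the fiber over the identity. We obtain the space of maps $\Theta(A\otimes X)\to\Theta X$ under $\Theta X$ in $\Co(\Fun(I,\PP))$. Here working under $\Theta X$ forces the two outer components to be identities. Since $\Theta X$ is pointed, the category under it is the same whether computed with $\PP$ or with $\PP_{1/}$. We conclude by the full faithfulness of $\Theta$.

(2) The bicomodule $Q^n$ is cofree. So forgetting to the middle component and composing with $\pi$ gives an equivalence
\begin{equation}\label{eq:cofree}
\Map_{\Co(\W)_{X/}}(A\otimes X,Q^n)\simeq\Map_{\W_{\BB/}}(A\otimes\BB,\BB^{\otimes n}).
\end{equation}
Lemma~\ref{L:cent}(2) describes the representing algebra. Finally $X$ is the limit of $Q^\bullet$ in bicomodules: this is the bar resolution of an algebra in $\W^{\op}$, which may be computed in presheaves. Now use (1).
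\end{proof}

Let $\V=D(k)$ and let $R$ be an $E_\infty$-algebra over $k$. Extending scalars in the action of $\Theta\Theta\Z_I(B)$ on $\MM_I$ gives a map of $E_3$-algebras in $D(R)$,
\begin{equation}\label{eq:bc}
\Z_I(B)\otimes R\longrightarrow\Z_I(B\otimes R).
\end{equation}

\begin{cor}\label{C:bc}
If $R$ is perfect as a $k$-module, then \eqref{eq:bc} is an equivalence.
\end{cor}

\begin{proof}
The equivalences of mapping spaces in Lemma~\ref{L:D} and Proposition~\ref{P:alg} commute with extension of scalars. The functor $-\otimes R$ preserves limits. Thus \eqref{eq:bc} is obtained by two totalizations from the maps
\[
\underline{\Hom}(\BB^{\otimes m},\BB^{\otimes n})\otimes R\to\underline{\Hom}_R(\BB^{\otimes m}\otimes R,\BB^{\otimes n}\otimes R).
\]
These are equivalences because $R$ is dualizable.
\end{proof}

\subsection{Proof of Theorem~\ref{T:E3}}
Let $B$ be a dg bialgebra with cofibrant underlying complex, and suppose $1\in I$. Write $\Hom_I$ for the complex of strict natural transformations of $I$-diagrams, and $C^\bullet=C^\bullet(\BB)$ for the cosimplicial dg algebra of \S\ref{S:GS}.

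\begin{lem}\label{L:strict}
The map $\Hom_I(\BB^{\otimes m},\BB^{\otimes n})\to\underline{\Hom}(\BB^{\otimes m},\BB^{\otimes n})$ is an equivalence.
\end{lem}

\begin{proof}
The diagram $\BB^{\otimes m}$ is the direct sum of the constant diagram $k$ and of the augmentation ideal $J_m$ of $B^{\otimes m}$, placed at the vertex $1$. The complex $J_m$ is cofibrant. Let $Y$ be any diagram. The derived hom from the constant diagram to $Y$ is the value of $Y$ at the first vertex. The derived hom from $J_m$ to $Y$ is $\Hom(J_m,Y_1)$ if $2\notin I$, and is the homotopy fiber of $\Hom(J_m,Y_1)\to\Hom(J_m,Y_2)$ if $2\in I$. For $Y=\BB^{\otimes n}$ this last map is split surjective. So in all cases the derived hom agrees with the strict one.
\end{proof}

\begin{prop}\label{P:cap}
There is an equivalence $C^\bullet\simeq H^\bullet$ of cosimplicial algebras in $D(k)$, natural for restriction in $I$.
\end{prop}

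\begin{proof}
Consider the two-sided bar complex
\[
N^n=\bigoplus_{m\ge0}\BB\otimes\BB^{\otimes m}[m]\otimes\BB^{\otimes(n+2)}
\]
of the algebra map $\Delta^{(n+2)}:\BB\to\BB^{\otimes(n+2)}$. Give each summand the tensor product of the bicomodule structures of its factors, where $\BB^{\otimes(n+2)}$ has its cofree structure. The faces are bicomodule maps, so $N^n$ is a bicomodule. It is objectwise cofibrant as a complex.

View an element $c\in C^n$ of arity $p$ as a bicomodule map $\BB^{\otimes p}\to\BB^{\otimes(n+2)}$, and let it act by the cap product
\[
c\cdot(x_0\,|\,x_1,\dots,x_m\,|\,q)=\pm\big(x_0\,|\,x_1,\dots,x_{m-p}\,|\,c(x_{m-p+1},\dots,x_m)\,q\big),
\]
which is zero if $m<p$. This is the usual left dg module structure over the Hochschild cochain algebra. It consists of bicomodule maps. It commutes with left multiplication on $x_0$ and with right multiplication on $q$, and it is compatible with the cosimplicial operators.

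Thus $(\BB,N^\bullet,\BB)$ is a $(C^\bullet\otimes X)$-$Q^\bullet$-bimodule in cosimplicial triples. Its augmentation to $Q^\bullet$ is a quasi-isomorphism of $X$-$Q^\bullet$-bimodules. Replace $C^\bullet$ by a functorial cofibrant replacement in dg algebras, so that all complexes involved are cofibrant, and pass to $D(k)$. Apply Lemma~\ref{L:cent}(1) in $\Fun(\Delta,\Co(\Fun(I,D(k))))$. We obtain a map $C^\bullet\otimes X\to Q^\bullet$ of algebras under $X$. By Proposition~\ref{P:alg}(2), this is a map of cosimplicial algebras $C^\bullet\to H^\bullet$.

We check that it is an equivalence in each degree $n$. Under \eqref{eq:cofree}, it is classified by the bimodule obtained from $N^n$ by extension of scalars along $\pi$. This bimodule is the bar resolution of the $\BB$-$\BB^{\otimes n}$-bimodule $\BB^{\otimes n}$, with $C^n$ acting by cap products. Composing the action of $c$ with the augmentation gives $(x_0|x_1,\dots,x_p|q)\mapsto\pm x_0\,c(x_1,\dots,x_p)\,q$. Hence $C^n\to H^n$ is the canonical map
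\[
\Tot\Hom_I(\BB^{\otimes\bullet},\BB^{\otimes n})\to\Tot\underline{\Hom}(\BB^{\otimes\bullet},\BB^{\otimes n}).
\]
It is an equivalence by Lemma~\ref{L:strict}. The whole construction commutes with restriction of diagrams.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:E3}]
The limit of a cosimplicial dg algebra is computed by its normalized total complex with the Alexander--Whitney product. By Propositions~\ref{P:alg} and~\ref{P:cap}, $\Z_I(B)$ is therefore equivalent, as an associative algebra, to the algebra of normalized cochains in
\[
\prod_{m,n\ge0}\Hom_I(\BB^{\otimes m},\BB^{\otimes n})[-m-n]
\]
with the cup product. For $I=\{1\}$ this proves (1).

If $0\in I$, an element of $\Hom_I$ is a cochain $f$ such that $f(1\otimes\dots\otimes1)$ is a multiple of $1\otimes\dots\otimes1$. This condition is automatic for normalized cochains with $m\ge1$. For $m=0$ and $n\geq1$ it forces a normalized cochain to vanish. Dually, the condition imposed by $2\in I$ removes exactly the normalized cochains with $n=0$ and $m\ge1$.

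Put $a=1$ if $0\in I$ and $a=0$ otherwise, and put $b=1$ if $2\in I$ and $b=0$ otherwise. For $I\ne\{1\}$ we have found the direct sum of $k$ and the normalized part of $C_{a,b}(B)$. The augmentation is the projection to $k$, and the restriction maps are the inclusions. Passing to augmentation ideals proves (2).
\end{proof}

\section{Moduli problems of bialgebras}

For an augmented $E_\infty$-algebra $R$ over $k$, the space $\Def_B(R)$ is the fiber of $\Bialg(D(R))^\simeq\to\Bialg(D(k))^\simeq$ over $B$. It is pointed by $B\otimes R$.

\begin{prop}\label{P:loops}
Let $k$ be a commutative ring and let $B$ be a homotopy bialgebra. For $R$ augmented and perfect over $k$, there is an equivalence of $E_3$-groups $\Omega^3\Def_B(R)\simeq1+\z(B)\otimes\m_R$, natural in $R$.
\end{prop}

\begin{proof}
We first work in a general $\V$. The assignment $B\mapsto\MM_{[2]}$ is the composite of fully faithful functors
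\[
\Bialg(\V)^{\op}\longrightarrow\Alg(\PP)_{/1}\longrightarrow(\QQ_{1/})_{/1}.
\]
The first is $\Theta$ followed by duality, using $\coAlg(\PP_{1/})=\coAlg(\PP)_{1/}$. The second is the Yoneda embedding followed by $\Theta$. The target is the category of $[2]^{\op}$-diagrams in $\QQ$ whose restriction to $\{0,2\}$ is identified with the identity of the unit. Hence, naturally in $\V$,
\begin{equation}\label{eq:aut}
\Omega_B\Bialg(\V)^\simeq\simeq\operatorname{fib}\big(\Aut(\MM_{[2]})\to\Aut(\MM_{\{0,2\}})\big)
\end{equation}
as groups.

For a pointed object $(\mathcal M,x)$ of $\Pr(\X)$ we have $\Omega_x\Map(1,\mathcal M)\simeq GL_1(\End(x))$, compatibly with the lax monoidal structures. Since $\Aut(\MM_I)=GL_1(\mathcal E_I)$, two applications of this formula give an equivalence of $E_3$-groups $\Omega^2\Aut(\MM_I)\simeq GL_1(\Z_I)$.

Now extend scalars from $k$ to $R$. The algebra $\Theta\Theta(\Z_I(B)\otimes R)$ acts on the diagram $\MM_I(B\otimes R)$, functorially in $R$ and compatibly with restriction in $I$. This action defines natural maps of $E_3$-groups
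\[
GL_1(\Z_I(B)\otimes R)\longrightarrow\Omega^2\Aut(\MM_I(B\otimes R)).
\]
For a fixed $R$, this map is obtained by applying $GL_1$ to \eqref{eq:bc}. So it is an equivalence by Corollary~\ref{C:bc}. With \eqref{eq:aut} we obtain
\[
\Omega^3_{B\otimes R}\Bialg(D(R))^\simeq\simeq\operatorname{fib}\big(GL_1(\Z_{[2]}(B)\otimes R)\to GL_1(R)\big),
\]
naturally in $R$. Taking the fiber of the reduction along $R\to k$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Def}(1)]
The first assertion is Proposition~\ref{P:loops}. Let $R=R_0\times_{R_{01}}R_1$ be a pullback as in \S\ref{S:FMP}. The functor
\[
D(R)\to D(R_0)\times_{D(R_{01})}D(R_1)
\]
is fully faithful, and it is an equivalence on modules with cohomology bounded above \cite[Theorem 16.2.0.2]{SAG}. Since $\Bialg$ preserves limits and fully faithful functors, the comparison map for $\Def_B$ is $(-1)$-truncated. So $\Omega\Def_B\simeq\Omega\Def_B^\wedge$, and Lemma~\ref{L:loops}(1) gives
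\[
\Def_B^\wedge\simeq\big(\mathbb B^3(1+\z(B)\otimes\m)\big)^\wedge.
\]

Finally, an $R$-module $M$ has a finite filtration whose quotients are shifts of $k\otimes_RM$. If the cohomology of $B$ is bounded above, the same is thus true of all its deformations. The comparison map is then an equivalence.
\end{proof}

\section{Bialgebras versus algebras over a prop}

In this section we prove Theorem~\ref{T:Prop}, and then compare symmetric monoidal functors with morphisms of dg props. We use the fully faithful, product-preserving Rezk nerve $N_p\X=\Fun([p],\X)^\simeq$. The free $E_\infty$-monoid on a space $T$ is written $\mathbb F(T)$. It satisfies $\mathbb F(T)\otimes\mathbb F(T')\simeq\mathbb F(T\times T')$ for the tensor product of $E_\infty$-monoids \cite{GGN}.

\subsection{Factorization systems}
For an $\infty$-category $\V$, let $\Sq(\V)$ be the bisimplicial space $(p,q)\mapsto\Map([p]\times[q],\V)$. Let $L$ be the left adjoint of $\Sq$. If $\mathcal K$ is an ordinary category with an orthogonal factorization system, let $\Fact(\mathcal K)\subset\Sq(\mathcal K)$ consist of the grids whose morphisms lie in the left class in the first direction and in the right class in the second. The next lemma is in the spirit of \cite{LZ,Jur}. We prove the form we need.

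\begin{lem}\label{L:glue}
The canonical functor $e:L\Fact(\mathcal K)\to\mathcal K$ is an equivalence.
\end{lem}

\begin{proof}
We regard $e$ as a natural transformation $L\Fact\to U$, where $U$ is the forgetful functor on the $(2,1)$-category of categories with a factorization system. The grids $[p]\times[q]$ span a full subcategory isomorphic to $\Delta\times\Delta$. The transformation $e$ is invertible on it, and $L\Fact$ is by definition the left Kan extension of its restriction to it. So it suffices to construct a natural section $s$ of $e$. Indeed $se$ is then the identity on grids, hence everywhere.

Let $\Ar[n]=\{(a,b):0\le a\le b\le n\}$. Its left class consists of the morphisms fixing $a$, and its right class of those fixing $b$. This is the free factorization system on $[n]$ \cite{KT}, so $N_n\mathcal K\simeq\Map(\Ar[n],\mathcal K)$. By the Yoneda lemma, natural transformations $U\to F$ are therefore cosimplicial families of functors $[n]\to F(\Ar[n])$. Hence $s$ exists as soon as $e$ is invertible on each $\Ar[n]$.

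A $(p,q)$-simplex of $\Fact(\Ar[n])$ is a pair of monotone maps $b:[p]\to[n]$ and $a:[q]\to[n]$ with $a(q)\le b(0)$. So $\Fact(\Ar[n])$ is the union of the representable subobjects $R_i=\{a\le i\le b\}$, and
\[
(R_0\cup\dots\cup R_i)\cap R_{i+1}=\{a\le i,\ i+1\le b\}.
\]
We show by induction that $L(R_0\cup\dots\cup R_i)$ is the poset $Y_i=\{(a,b)\in\Ar[n]:a\le i\}$. This is clear for $i=0$. With $J=[i+1,n]$, the next stage is the pushout
\[
Y_i\amalg_{[0,i]\times J}([0,i+1]\times J)\simeq Y_i\amalg_{\{i\}\times J}([i,i+1]\times J).
\]
This mapping cylinder is the cartesian fibration over $[1]$ classified by the inclusion $J\cong\{i\}\times J\subset Y_i$ \cite[\S3.2.2]{HTT}. That fibration is $Y_{i+1}$, since an element of $Y_i$ lies below $(i+1,j)$ exactly when it lies below $(i,j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Prop}}
Let $\As$ be the envelope of the non-unital associative operad. It is the category of finite sets and surjections with totally ordered fibers. We use the normal form for morphisms of $\Bi$ \cite{Pir,Lack,Mar}. The categories $\As^{\op}$ and $\As$ embed in $\Bi$, and every morphism is a morphism of $\As^{\op}$ followed by one of $\As$, uniquely up to a unique permutation. Thus $(\As^{\op},\As)$ is a factorization system on $\Bi$, and both classes are stable under tensor products.

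Replacing $\V$ by $\Fun([n],\V)$, we see that it suffices to prove the theorem on maximal $\infty$-groupoids. We have
\[
\Bialg^{\nun}(\V)^\simeq=\Map_{\SM}(\As^{\op},\Fun^\otimes(\As,\V)).
\]
Apply the Rezk nerve twice. The pointwise monoid structure on a space of monoid maps is the internal hom of $E_\infty$-monoids. Hence, naturally in $\V$,
\begin{equation}\label{eq:bisimp}
\Bialg^{\nun}(\V)^\simeq\simeq\Map(\mathbf D,\Sq\V),\qquad\mathbf D_{p,q}=N_p(\As^{\op})\otimes N_q(\As),
\end{equation}
where maps are taken in bisimplicial $E_\infty$-monoids.

A chain in $\As$ decomposes uniquely according to the elements of its last term. So $N_q\As=\mathbb F(T_q)$, where $T_q$ is the groupoid of chains ending at a point. Likewise $N_p\As^{\op}=\mathbb F(T'_p)$, where the chains in $T'_p$ start at a point. Therefore $\mathbf D_{p,q}=\mathbb F(T'_p\times T_q)$.

The generating bialgebra of $\Bi$ corresponds under \eqref{eq:bisimp} to a map $\mathbf D\to\Sq(\Bi)$. It sends $(t',t)$ to the grid $(x,y)\mapsto t'_x\times t_y$, whose morphisms are comultiplications in the first direction and multiplications in the second. So it lands in $\Fact(\Bi)$.

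By unique factorization, a grid in $\Fact(\Bi)$ is freely determined by its restriction to the path $(0,0)\to(0,q)\to(p,q)$. Thus
\[
\Fact(\Bi)_{p,q}\simeq\mathbb F(T_q)\times_{\mathbb F(*)}\mathbb F(T'_p)\simeq\mathbb F(T'_p\times T_q).
\]
The grid of $(t',t)$ restricts on this path to $t$ followed by $t'$. So $\mathbf D\to\Fact(\Bi)$ is an equivalence.

The functors $\Fact$ and $\Sq$ preserve products. Applying Lemma~\ref{L:glue} to all cartesian powers of $\Bi$ then gives $\Map_{\SM}(\Bi,\V)\simeq\Map(\Fact\Bi,\Sq\V)$ in bisimplicial $E_\infty$-monoids. With \eqref{eq:bisimp}, this proves the theorem.\qed

\subsection{Free props and dg props}
A prop $P$ in sets is \emph{reduced} if $P(0,0)$ is a point and $P(m,0)=P(0,m)=\emptyset$ for $m>0$. The prop $\Bi$ is reduced. Every prop defines an object of $\SM_{\Sigma/}$, and an object of $\SM_{\Sigma/}$ is a symmetric monoidal $\infty$-category with a chosen object. The following lemma is closely related to the theory of $\infty$-properads of \cite{BS}, and we give a direct proof.

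\begin{lem}\label{L:free}
Let $P$ be the free prop in sets on generators $e$ of arities $(m_e,n_e)$, with $m_e,n_e\ge1$. For every $(\V,x)\in\SM_{\Sigma/}$, evaluation is an equivalence
\[
\Map_{\SM_{\Sigma/}}(P,\V)\simeq\prod_e\Map_\V(x^{\otimes m_e},x^{\otimes n_e}).
\]
\end{lem}

\begin{proof}
Morphisms of $P$ are isomorphism classes of directed acyclic graphs with numbered legs. Each vertex is labelled by a generator and has ordered inputs and outputs, and edges without vertices are allowed. Such graphs have no automorphisms, since every vertex can be reached from an input leg.

It follows that $N_pP$ is the groupoid of graphs with unnumbered legs, equipped with a \emph{level function} from the vertices to $\{1,\dots,p\}$ which is non-decreasing along edges. This is the free $E_\infty$-monoid on the connected graphs with a level function. Let $N^{(r)}\subset NP$ be the simplicial submonoid of graphs whose components have at most $r$ vertices. Then $N^{(0)}=N\Sigma$, and $NP$ is the union of the $N^{(r)}$.

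Let $\Gamma$ be a connected graph with $r\ge1$ vertices. Let $K_\Gamma$ be the nerve of the poset of sets of vertices which are closed under predecessors. Sending such a set to the set of edges of the corresponding cut defines a map $K_\Gamma\to NP$. Let $K^\partial_\Gamma\subset K_\Gamma$ consist of the chains which do not contain both the empty set and the set of all vertices. These chains map to $N^{(r-1)}$, and the other $p$-simplices of $K_\Gamma$ are in bijection with the level functions on $\Gamma$. So $N^{(r)}$ is the pushout of $N^{(r-1)}$, in simplicial $E_\infty$-monoids, along
\[
\mathbb F(\operatorname{colim}_\Gamma K_\Gamma^\partial)\to\mathbb F(\operatorname{colim}_\Gamma K_\Gamma).
\]
The colimits are over the groupoid of connected graphs with $r$ vertices.

For $r=1$, the graphs are the generators, they have no automorphisms, and $K^\partial_\Gamma\subset K_\Gamma$ is $\partial\Delta^1\subset\Delta^1$. Thus maps $N^{(1)}\to N\V$ under $N\Sigma$ form the product in the statement. It remains to show that $K^\partial_\Gamma\subset K_\Gamma$ is inner anodyne for $r\ge2$.

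Let $S$ be the nerve of the poset of proper non-empty closed sets. Then
\[
K_\Gamma=\Delta^0\star S\star\Delta^0,\qquad K_\Gamma^\partial=(\Delta^0\star S)\cup(S\star\Delta^0).
\]
Since $\Gamma$ is connected and $r\ge2$, the set $M$ of its minimal vertices is proper. Every non-empty closed set $Y$ meets $M$, so the inclusions $Y\supset Y\cap M\subset M$ contract $S$.

For $S_0\subset S_1$ consider the inclusion
\[
(\Delta^0\star S_1)\cup(S_1\star\Delta^0)\cup(\Delta^0\star S_0\star\Delta^0)\subset\Delta^0\star S_1\star\Delta^0.
\]
For the horn $\Lambda^n_i\subset\Delta^n$ it is the inner horn $\Lambda^{n+2}_{i+1}\subset\Delta^{n+2}$. By saturation, it is inner anodyne whenever $S_0\subset S_1$ is anodyne. Take $S_0=\{M\}$ and $S_1=S$. The source is then obtained from $K_\Gamma^\partial$ by filling one horn $\Lambda^2_1$. This finishes the proof.
\end{proof}

Now let $k$ be a field of characteristic zero. Dg props form a model category whose weak equivalences and fibrations are defined aritywise \cite[Theorem 5.5]{Fre}. A dg prop $Q$ gives a simplicial prop with operations $Z^0(Q(m,n)\otimes\mathcal A_\bullet)$, hence an object $Q^\infty$ of $\SM_{\Sigma/}$. Quasi-isomorphisms give equivalences. The same procedure, applied to the dg category of cofibrant modules over a commutative dg algebra $S$, gives $D(S)$.

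\begin{prop}\label{P:rect}
For a reduced prop $P$ in sets and a dg prop $Q$, the natural map from the derived mapping space
\[
\Map_{\mathrm{dgProp}}(kP,Q)\longrightarrow\Map_{\SM_{\Sigma/}}(P,Q^\infty)
\]
is an equivalence.
\end{prop}

\begin{proof}
If $P$ is free, both sides are $\prod_eZ^0(Q(m_e,n_e)\otimes\mathcal A_\bullet)$ by Lemma~\ref{L:free}. In general, let $P_\bullet\to P$ be the cotriple resolution for the forgetful functor from reduced props to families of sets indexed by $m,n\ge1$. Each $P_j$ is free, and each $P_\bullet(m,n)\to P(m,n)$ is a weak equivalence.

The ordinary nerve of $P_j$ is, in each degree, a disjoint union of products of sets $P_j(m,n)$. So these nerves realize degreewise to the nerve of $P$. Hence $P$ is the colimit of $P_\bullet$ in $\infty$-categories, and therefore in $\SM_{\Sigma/}$, since the colimit is sifted.

Props are algebras over a colored operad. So sifted homotopy colimits of dg props are computed aritywise, by \cite[Theorem 4.1.1]{Hin2} and \cite[Proposition 3.2.3.1]{HA}. Hence $kP$ is the homotopy colimit of $kP_\bullet$. Both sides of the map are therefore the totalizations of their values on $P_\bullet$.
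\end{proof}

\section{Identification of the deformation complexes}\label{S:Ident}

Let $k$ be a field of characteristic zero. Fix a quasi-free cofibrant resolution $P_\infty\to k\Bi$, for instance the minimal model of \cite{Mar,MV}. It determines a morphism $u:\Bi\to(k\Bi)^\infty\simeq(P_\infty)^\infty$.

Let $B$ be a homotopy bialgebra, and choose a complex representing it, which we also call $B$. By Theorem~\ref{T:Prop} and Proposition~\ref{P:rect}, its structure, with unit and counit forgotten, is induced by a morphism $\varphi:P_\infty\to\End_B$ which is unique up to homotopy. For a dg bialgebra, $\varphi$ is the obvious morphism.

We recall the deformation $L_\infty$-algebra $\g^+$ of $\varphi$ from \cite{MV,Mer} and \cite[\S3]{GY}. A $p$-simplex of $\MC_\bullet(\g^+\otimes\m_R)$ is a pair $(\delta,\psi)$. Here $\delta$ is a Maurer--Cartan element of $\End(B)\otimes\m_R\otimes\mathcal A_p$. The element $\psi$ is a $P_\infty$-algebra structure on $(B\otimes R\otimes\mathcal A_p,\,d+\delta)$, with operations in $\End_B\otimes R\otimes\mathcal A_p$, which is congruent to $\varphi$ modulo $\m_R$. There is an exact sequence of $L_\infty$-algebras and strict morphisms
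\[
0\to\g\to\g^+\to\End(B)\to0,
\]
where $\g$ corresponds to $\delta=0$. For the minimal model and a dg bialgebra, the complex underlying $\g^+$ is $C_{GS}(B)[2]$.

\begin{prop}\label{P:MC}
There is an equivalence of groups $\Omega\MC_\bullet(\g^+\otimes\m_R)\simeq\Omega\Def_B(R)$, natural in the artinian algebra $R$.
\end{prop}

\begin{proof}
\emph{Units.} For a monoidal $\infty$-category $\X$, the functor $\Alg(\X)\to\Alg^{\nun}(\X)$ is an equivalence onto the subcategory of quasi-unital algebras and quasi-unital maps \cite[Theorem 5.4.3.8]{HA}. So it is a monomorphism of $\infty$-categories. The same holds for coalgebras, and $\coAlg$ preserves monomorphisms because it preserves limits. Therefore $\Bialg(\V)^\simeq\to\Bialg^{\nun}(\V)^\simeq$ is an inclusion of components. By Theorem~\ref{T:Prop}, we may thus replace $\Def_B(R)$ by the fiber $F(R)$ of
\[
\Fun^\otimes(\Bi,D(R))^\simeq\to\Fun^\otimes(\Bi,D(k))^\simeq
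\]
over $B$.

\emph{Deformations of the complex.} Let $E_\bullet$ be the component of $0$ in the Kan complex $\MC_\bullet(\End(B)\otimes\m_R)$. Every $p$-simplex of $E_\bullet$ is gauge equivalent to $0$ in $\End(B)\otimes\m_R\otimes\mathcal A_p$ \cite[\S8]{Hin1}. So $E_\bullet$ is the quotient of the contractible simplicial group $1+(\End(B)\otimes\m_R\otimes\mathcal A_\bullet)^0$ by its subgroup of cycles. This subgroup is a model for the group of automorphisms of $B\otimes R\in D(R)$ trivialized over $k$. Hence sending $\delta$ to the module with differential $d+\delta$ identifies $E_\bullet$ with the base component $E(R)$ of the space of deformations of $B$ as an object of $D(k)$.

\emph{The comparison map.} Let $\MC^\circ_\bullet\subset\MC_\bullet(\g^+\otimes\m_R)$ and $F^\circ(R)\subset F(R)$ be the preimages of $E_\bullet$ and $E(R)$. They are unions of components which contain the base points.

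A $p$-simplex of $\MC^\circ_\bullet$ is a $P_\infty$-algebra whose underlying module is isomorphic to $B\otimes R\otimes\mathcal A_p$, and hence is cofibrant. Composing with $u$, it gives a symmetric monoidal functor $\Bi\to D(R\otimes\mathcal A_p)$ whose reduction modulo $\m_R$ is $B\otimes\mathcal A_p$. Since $k\to\mathcal A_p$ is a quasi-isomorphism, the spaces of such functors form a constant simplicial space with value $F(R)$. Realization gives a natural map $\theta:\MC^\circ_\bullet\to F^\circ(R)$, lying over the equivalence $E_\bullet\simeq E(R)$.

\emph{The fibers.} The map $\MC^\circ_\bullet\to E_\bullet$ is a Kan fibration \cite[Proposition 4.7]{Get}. Its fiber $\MC_\bullet(\g\otimes\m_R)$ is the fiber over $\varphi$ of the Kan fibration
\[
\Hom(P_\infty,\End_B\otimes R\otimes\mathcal A_\bullet)\to\Hom(P_\infty,\End_B\otimes\mathcal A_\bullet).
\]
These two simplicial sets are the derived mapping spaces from $k\Bi$ to $\End_B\otimes R$ and to $\End_B$.

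Since $R$ is finite dimensional, $(\End_B\otimes R)^\infty\to D(R)$ is fully faithful. So the fiber of $F^\circ(R)\to E(R)$ is the fiber over $B$ of
\[
\Map_{\SM_{\Sigma/}}(\Bi,(\End_B\otimes R)^\infty)\to\Map_{\SM_{\Sigma/}}(\Bi,(\End_B)^\infty).
\]
By its construction, $\theta$ induces between these fibers the map given by Proposition~\ref{P:rect}, which is an equivalence. The base $E(R)$ is connected, so $\theta$ is an equivalence. Taking loops concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Def}(2)]
Propositions~\ref{P:MC} and~\ref{P:loops} give natural equivalences of $E_3$-groups
\[
\Omega^3\MC_\bullet(\g^+\otimes\m_R)\simeq\Omega^3\Def_B(R)\simeq1+\z(B)\otimes\m_R.
\]
By Lemma~\ref{L:loops}(2), $\g^+\simeq\z(B)[2]$.
\end{proof}

\section{The symmetric bialgebra}

The argument below follows Hinich and Lemberg \cite{HL}, who reduced formality to the non-vanishing of the bracket. Theorem~\ref{T:Def} supplies this non-vanishing for our structure.

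\begin{proof}[Proof of Corollary~\ref{C:Sym}]
Let $B=\Sym V$. Restrict a normalized cochain to $\Lambda^mV\subset B^{\otimes m}$ and project its values to $\Lambda^nV$. The Hochschild--Kostant--Rosenberg theorem and its dual show that this gives an isomorphism
\[
H:=H^*(C^{full}_{GS}(B))\cong\Lambda V^*\otimes\Lambda V,
\]
see also \cite[\S3]{HL}. On primitive arguments and normalized cochains, \eqref{eq:cup} reduces to $\pm f(x)\otimes g(y)$. So this is an isomorphism of algebras.

The Browder bracket of $H$ is a biderivation of degree $-2$. It is thus determined by a symmetric form on $H^1=V\oplus V^*$. Our constructions are natural for automorphisms of $B$, so this form is $GL(V)$-invariant. It is therefore a multiple $c$ of the duality pairing.

We show that $c\neq0$. The Lie algebra $H^0(\g^+)$ consists of the endomorphisms of $B$ which are both derivations and coderivations, with the commutator bracket. This is $\mathfrak{gl}(V)$, which is not abelian. By Theorem~\ref{T:Def}(2), the Lie bracket of $H^0(\z(B)[2])=H^2(C_{GS}(B))$ is non-zero. This bracket is a natural bilinear operation of degree $-2$ on the cohomology of non-unital $E_3$-algebras. So it comes from $H_2(E_3(2))\cong k$, and is a multiple of the Browder bracket. Hence the Browder bracket on $H^2(C_{GS}(B))$ is non-zero.

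The components of the differential from bidegrees $(1,0)$ and $(0,1)$ to bidegree $(1,1)$ vanish, because $B$ is cocommutative and commutative. So $H^2(C_{GS}(B))\to H$ is injective. It preserves brackets by Theorem~\ref{T:E3}(2), and thus $c\ne0$.

After rescaling $V^*$, the algebra $H$ is the $3$-Poisson algebra studied in \cite[\S2]{HL}. It is proved there to be intrinsically formal: every homotopy $3$-Poisson algebra, equivalently every $E_3$-algebra, with this cohomology is formal. This gives the formality of $C^{full}_{GS}(B)$.

Finally $H_2(E_4(2))=0$, so the Browder bracket of degree $-2$ vanishes for any $E_3$-algebra which comes from an $E_4$-algebra. It vanishes neither for $C^{full}_{GS}(B)$ nor for $\z(B)$.
\end{proof}

\end{document}
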